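\documentclass{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=\arabic*)}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\til}[1]{\widetilde{#1}}
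\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dvol}{\textnormal{dvol}}
\newcommand{\off}{\textnormal{off}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator*{\Res}{Res}

\title{Eigenvalues of the Lorentzian Dirac operator\\ and the spectral action of spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We consider the Dirac operator of a globally hyperbolic spacetime between two compact Cauchy hypersurfaces, with Atiyah--Patodi--Singer boundary conditions.
First, we prove that this hyperbolic, non-self-adjoint operator has discrete and finitely summable spectrum.
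Second, we prove that the spectral action, defined as a sum over its complex eigenvalues, has a complete asymptotic expansion, provided that no light ray bouncing between the two hypersurfaces is periodic.
In every such spacetime this condition holds for almost every position of the second hypersurface, and it cannot be omitted.
The coefficients are the Lorentzian Seeley--DeWitt invariants, plus boundary terms.
In four dimensions, the residue of the spectral zeta function at $s=1$ is a universal multiple of the Einstein--Hilbert action, and almost-commutative spacetimes yield the Einstein--Yang--Mills--Higgs action.
No symmetry, analyticity or smallness of the metric is assumed.
\end{abstract}

\section{Introduction}

According to the spectral action principle of Chamseddine and Connes \cite{CC97}, the action of gravity, coupled to gauge and Higgs fields, should depend only on the eigenvalues $\lambda$ of a Dirac operator.
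On a compact \emph{Riemannian} manifold, this is realised by the asymptotic expansion of $\sum_\lambda f(\lambda^2/\Lambda^2)$ as $\Lambda\to\infty$.
On a \emph{Lorentzian} manifold the Dirac operator is hyperbolic and its natural inner product is indefinite, so it is not even clear that there are eigenvalues to sum over.
Several substitutes are known.
Dang and Wrochna \cite{DW25} obtained the scalar curvature from complex powers of the scalar wave operator on asymptotically Minkowski and on ultrastatic spacetimes.
Together with Vasy, they treated the squared Dirac operator on small perturbations of Minkowski space \cite{DVW24} (see \cite{Sad26} for other signatures and further references).
These results describe the diagonal of a Schwartz kernel rather than a sum over eigenvalues, and they depend on the form of the metric at infinity.
Ronge \cite{Ron23,Ron26} extracts the same local invariants from causal Green's operators, without spectral theory.
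Geometric information has also been read off from the eigenvalues of other operators, namely the generator of time translations of a stationary spacetime \cite{SZ21} and the fermionic signature operator of a surface \cite{FM16}.

The purpose of this article is to prove that the principle holds in Lorentzian signature as a statement about the eigenvalues of the Dirac operator itself.
We start from van den Dungen's description \cite{Dun18} of this operator by a family of Dirac operators $D_t$ on spacelike hypersurfaces and a lapse function $N$.
We restrict it to the region $Z$ between two compact Cauchy hypersurfaces, and impose Atiyah--Patodi--Singer (APS) boundary conditions.
B\"ar and Strohmaier \cite{BS19} discovered that the resulting operator $\D$ is Fredholm, and computed its graded index (see \cite{DR21} for abstract families).
To our knowledge, its non-zero spectrum has not been studied.
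We will see that the spectrum is discrete, so that we can form the zeta function $\zeta(s)=\sum_{\lambda\neq0}(\lambda^2)^{-s}$.
For any four-dimensional globally hyperbolic spin spacetime with compact Cauchy hypersurfaces, and for almost every position of the final hypersurface, we then obtain
\begin{align}
\label{eq:intro}
\Res_{s=2}\zeta(s) &= \frac{i}{4\pi^2}\Vol(Z) , &
\Res_{s=1}\zeta(s) &= -\frac{i}{48\pi^2}\int_Z\Scal_g\,\dvol_g .
\end{align}

In Section \ref{sec:setup} we introduce $\D$, along with the Riemannian operators $\D_w$ which belong to the lapse functions $wN$, for $w>0$. The Lorentzian operator corresponds to $w=i$. (This way of Wick rotating has been studied for scalar operators in \cite{BN25}.)
We also introduce \emph{closed zigzags}, which are periodic light rays reflected at the two hypersurfaces, and we show that generically there are none.
In Section \ref{sec:resolvent} we construct the resolvent of $\D$, and we prove that the spectrum is always discrete (Theorem \ref{thm:discrete}).
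The construction rests on the fact that a large complex mass damps positive frequencies forwards in time and negative frequencies backwards in time.

In Section \ref{sec:Wick} we compare the two signatures. In the absence of closed zigzags we find that
\[
\Tr(\D^2+z)^{-k} \approx \sum_{w=1}^{2\ell+1} c_w \Tr(\D_w^2+z)^{-k} ,
\]
with universal constants $c_w$, and with an error smaller than any given power of $|z|^{-1}$ once $\ell$ is large (Theorem \ref{thm:Wick}).
Our main result (Theorem \ref{thm:main}) is deduced from this in Section \ref{sec:action}, using the Riemannian expansions of Grubb and Seeley \cite{GS95}.
It gives the meromorphic continuation of $\zeta$ and the expansion of the spectral action to all orders.
The closed zigzags play a role similar to that of the periodic orbits in \cite{DG75}. We show on the Einstein static universe that they can change even the leading term.

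We end this introduction with a word on scope.
The hypersurfaces are compact, and the $D_t$ are differential operators of Dirac type.
This covers almost-commutative geometries such as that of the Standard Model, but not the arbitrary families of spectral triples allowed in \cite{Dun18}, for which we have no substitute for light rays.

\section{The Dirac operator between two hypersurfaces}
\label{sec:setup}

\subsection{Product operators}

Let $M$ be a closed manifold of dimension $d\geq1$ with a fixed smooth positive density, let $E\to M$ be a Hermitian vector bundle, and let $\mH:=L^2(M,E)$.
We write $I:=[0,T]$, $Z:=M\times I$ and $n:=d+1$.

\begin{assumption}
We are given a smooth function $N\colon Z\to(0,\infty)$, and a smooth family $\{D_t\}_{t\in I}$ of formally self-adjoint first-order differential operators on $E$, such that $D_t^2$ has the scalar principal symbol $|\xi|_t^2$ for a Riemannian metric $g_t$ on $M$.
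\end{assumption}

On $\mH^{\oplus2}$ we consider the operators
\begin{align*}
\til D_t &:= \begin{pmatrix}D_t&0\\0&-D_t\end{pmatrix} , &
\mJ &:= \begin{pmatrix}0&1\\1&0\end{pmatrix} , &
\gamma &:= \begin{pmatrix}1&0\\0&-1\end{pmatrix} .
\end{align*}
Throughout this article, $w$ denotes an element of $(0,\infty)\cup\{i\}$.

\begin{defn}
On $L^2(I,\mH^{\oplus2})$ we define
\[
\D_w := -i\mJ\big( w^{-1}N^{-\frac12}\partial_tN^{-\frac12} + \til D_t \big) , \qquad \D:=\D_i .
\]
\end{defn}

The operator $\D$ is that of the Lorentzian product triple of \cite[Definition 5.1]{Dun18}.
For $w>0$, $\D_w$ is the operator called $\D_-$ in \cite[\S4.2]{Dun18}, for the lapse function $wN$.
In both cases, the principal symbol of $\D_w^2$ is given by the metric $g^w:=g_t+w^2N^2dt^2$.
We write $g:=g_t-N^2dt^2$ for the Lorentzian metric, and $\dvol_g=N\,\dvol_{g_t}dt$ for its volume density.

\begin{remark}
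\label{rem:Dirac}
Suppose that $n$ is even and $Z$ is spin.
If $N=1$, the normal vector field is geodesic, and \cite[\S3.3]{Dun18} identifies the Dirac operator of $g^w$ with $\D_w$. Here $D_t$ is the Dirac operator of $(M,g_t)$, moved to a fixed Hilbert space by parallel transport.
The same holds for any lapse function, if we use the parallel transport of $N^{-2}g$.
Indeed, on spinor-valued half-densities, multiplying a metric by $N^2$ replaces its Dirac operator $D$ by $N^{-\frac12}DN^{-\frac12}$, and we can apply this both on $Z$ and on the hypersurfaces.
We may also twist by a Hermitian bundle with unitary connection, trivialised by parallel transport along the curves $t\mapsto(x,t)$.
\end{remark}

\subsection{Boundary conditions}

For $t\in\{0,T\}$ let $F_t:=\sgn(D_t)$, where at each end we choose either $\sgn(0)=1$ or $\sgn(0)=-1$.
The involution $\epsilon_t:=F_t\oplus(-F_t)$ commutes with $\gamma$ and $\til D_t$, anticommutes with $\mJ$, and satisfies $\epsilon_t\til D_t=|\til D_t|$. We set $P_t^\pm:=\frac12(1\pm\epsilon_t)$.
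If $\psi$ and $\D_w\psi$ are square-integrable, then $\phi:=N^{-\frac12}\psi$ is a continuous function of $t$ with values in the Sobolev space $H^{-1}$ on $M$. Thus the following definition makes sense.

\begin{defn}
The domain of $\D_w$ consists of all $\psi=N^{\frac12}\phi\in L^2(I,\mH^{\oplus2})$ with $\D_w\psi\in L^2(I,\mH^{\oplus2})$ which satisfy the \emph{APS boundary conditions}
\begin{align}
\label{eq:APS}
P_0^+\phi(0)&=0 , & P_T^-\phi(T)&=0 .
\end{align}
\end{defn}

This domain is preserved by $\gamma$, and $\gamma\D_w=-\D_w\gamma$.

We now recall what is known in Riemannian signature.
There are a unique connection $\nabla$ and a unique endomorphism $\mathcal E$ such that $\D_w^2=-\tr_{g^w}\nabla^2-\mathcal E$.
We denote by $u_j(\D_w^2)\in C^\infty(Z)$ the traced Seeley--DeWitt coefficients \cite{Gil95}. They vanish for odd $j$, and the first two non-zero ones are
\[
u_0=\tr1 , \qquad u_2=\tr\big(\mathcal E+\tfrac16\Scal\big) .
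\]
Each $u_j$ is a universal polynomial in the inverse metric and in the covariant derivatives of $\mathcal E$ and of the curvatures.
The same polynomials define the Lorentzian invariants $u_j(\D^2)$.
In particular, $u_j(\D_w^2)$ is a Laurent polynomial in $w$ whose value at $w=i$ is $u_j(\D^2)$.
We use the notation
\[
s_j:=\frac{n-j}2 , \qquad S_\delta:=\{z\in\C\setminus\{0\} : -\pi+\delta\leq\arg z\leq-\delta\} \quad (0<\delta<\tfrac\pi2) .
\]

\begin{thm}[{\cite{GS95}, see also \cite[Eqs.\ (0.1) and (1.8)]{Gru03}}]
\label{thm:GS}
Let $w>0$. On the sections of Sobolev class $H^1$ which satisfy \eqref{eq:APS}, the operator $\D_w$ is self-adjoint.
There are numbers $a_j(w)$ and $a_j'(w)$, with $a_j'(w)=0$ for $j\leq n$, such that $\Tr e^{-\tau\D_w^2}\sim\sum_{j\geq0}(a_j(w)+a_j'(w)\log\tau)\tau^{-s_j}$ as $\tau\to0$, and such that for each integer $k>n/2$ we have
\[
\Tr(\D_w^2+z)^{-k} \sim \sum_{j\geq0}\big(a_j(w)-a_j'(w)\partial_s\big)\Big(\frac{\Gamma(k-s)}{\Gamma(k)}z^{s-k}\Big)\Big|_{s=s_j}
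\]
as $z\to\infty$ in $S_\delta$.
\end{thm}

We separate the contribution of the interior by writing
\begin{align}
\label{eq:Riem_coeff}
a_j(w) = w\,(4\pi)^{-\frac n2}\int_Zu_j(\D_w^2)\,\dvol_g + b_j(w) .
\end{align}
Then $b_0(w)=0$, and $b_j(w)$ and $a_j'(w)$ depend only on the data in an arbitrarily small neighbourhood of $\partial Z$.
(This is the usual locality of the heat trace. It applies because functions of $t$ preserve the domain, so that $e^{i\tau\D_w}$ propagates with finite speed in the variable $t$.)
For the spin Dirac operator in dimension $n=4$, the formulas of Dowker, Gilkey and Kirsten \cite{DGK99} (see \cite[Theorem 1]{GK00}) give
\begin{align}
\label{eq:DGK}
b_1(w) &= (4\pi)^{-\frac32}\Big(\frac4{3\pi}-1\Big)\Vol(\partial Z) , & b_2(w)&=0 .
\end{align}
Here $b_2$ vanishes because the mean curvature enters with the factor $1-\frac{3\pi}4\Gamma(\frac n2)\Gamma(\frac12)^{-1}\Gamma(\frac{n+1}2)^{-1}$.

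\subsection{Closed zigzags}

Let $\Phi^\pm_{t,t'}$ be the flow on $T^*M\setminus0$, from time $t'$ to time $t$, of the time-dependent Hamiltonian $\pm N|\xi|_t$.
These flows commute with dilations in $\xi$. Their trajectories are the null geodesics of $g$, with $\xi$ the spatial part of the momentum. We define
\[
\kappa_+:=\Phi^+_{T,0} , \qquad \kappa_-:=\Phi^-_{0,T} , \qquad \kappa:=\kappa_-\circ\kappa_+ .
\]
Thus $\kappa$ follows a light ray up to the final hypersurface, reflects it there, and follows it back.

\begin{defn}
A \emph{closed zigzag of length $j\geq1$} is a fixed point of $\kappa^j$ in $T^*M\setminus0$.
\end{defn}

We stress that the covector has to return to itself. A ray which closes up with a non-trivial redshift is not a closed zigzag.
The next result is proved by the argument which shows that the action spectrum of a Hamiltonian diffeomorphism has measure zero (cf.\ \cite{HZ94}).

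\begin{prop}
\label{prop:generic}
Suppose that $g_t$ and $N$ are defined for all $t\geq0$, and let $j\geq1$.
The set of $T>0$ for which $M\times[0,T]$ has a closed zigzag of length $j$ is closed, has measure zero, and does not accumulate at $0$.
\end{prop}
\begin{proof}
Closedness follows from homogeneity and the compactness of the cosphere bundle.
For $y=(x,\xi)$ we write $K(T,y):=\kappa^j(y)$.
The maps $\Phi^+_{T,0}$ and $(\Phi^-_{T,0})^{-1}$ preserve the one-form $\theta=\xi\cdot dx$, and by Euler's identity $\theta$ is positive on their derivatives with respect to $T$.
Both properties are stable under composition, so $K^*\theta=\theta+e\,dT$ with $e>0$.

Near a solution of $K(T,y)=y$, we write $K=(x',\xi')$ in a cotangent chart, and we consider the function $S(T,y):=\xi\cdot(x'-x)$.
At every solution we have $S=0$ and $dS=K^*\theta-\theta=e\,dT$.
Hence $\{S=0\}$ is locally the graph $T=\tau(y)$ of a smooth function, and every solution is a critical point of $\tau$.
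By Sard's theorem, the corresponding values of $T$ form a null set.
Finally, for $T=0$ every $y$ is a solution, so that $S(0,y)=0$ and $\partial_TS(0,y)>0$. By compactness, there are no solutions for small $T>0$.
\end{proof}

\section{The resolvent}
\label{sec:resolvent}

We fix $\delta$, and for $z\in S_\delta$ we let $m:=z^{\frac12}$. Square roots are always taken with positive real part.
It is convenient to work with the operator $\D_w':=N^{-\frac12}\D_wN^{\frac12}$, which is similar to $\D_w$. It satisfies
\begin{align}
\label{eq:A}
\D_w'-im = -iw^{-1}B^{-1}(\partial_t+wA) , \qquad A:=A_0+mB , \quad A_0:=N^{\frac12}\til D_tN^{\frac12} , \quad B:=N\mJ .
\end{align}
Our task is to invert $\partial_t+wA$, under the conditions \eqref{eq:APS}, for large $|m|$.

\subsection{Families of operators}

We write $h:=|m|^{-1}$, $\mu:=hm$ and $\Delta:=\til D_0^2$.
The Sobolev spaces $H^s$ of sections of $E\oplus E$ over $M$ carry the norms $\|u\|_s:=\|(1+h^2\Delta)^{s/2}u\|$.
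The operators below are families, defined for sufficiently small $h$.
Estimates are uniform in $m$ and in auxiliary parameters such as $t$, but \emph{no uniformity in $w$ is required}.

Let $\B^r$ be the space of families which are uniformly bounded from $H^{s+r}$ to $H^s$ for each $s\in\R$, and let $\B^{-\infty}:=\bigcap_r\B^r$.
Let $\Psi^r\subset\B^r$ be the space of semiclassical pseudodifferential operators whose symbols are bounded in $S^r=S^r_{1,0}$ (see \cite[Ch.\ 14]{Zwo12}).
When such an operator depends on $t$, we ask the same of all its $t$-derivatives.
We fix a quantisation $\Op$ with $\Op(1)=1$.
Principal symbols live in $S^r/hS^{r-1}$, and identities between them are understood in this quotient.

\begin{defn}
A family is called \emph{negligible} if it lies in $h^k\B^{-k}$ for all $k\geq0$.
It is called \emph{damped of order $r$} if it lies in
\[
\V^r := \bigcap_{k=0}^\infty h^{k/2}\B^{r+k/2} .
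\]
A collection $\{X_w\}_w$ in $\B^0$ is called \emph{polynomial} if for every $k$ there is a Laurent polynomial $Y$ with coefficients in $\B^0$, such that $X_w-Y(w)\in h^k\B^{-k}$ for each $w$.
Polynomial collections in $\Psi^0$ are defined in the same way.
\end{defn}

Sums and products of polynomial collections are polynomial.
A product of elements of $\V^r$ and $\B^{r'}$ lies in $\V^{r+r'}$, and a product of elements of $\V^r$ and $\B^{-\infty}$ is negligible.
We will use three further standard facts.
\begin{enumerate}[label=(\alph*)]
\item If $f$ ranges over a bounded set of symbols of order $r/2$ on $[0,\infty)$, then $f(h^2\til D_t^2)\in\Psi^r$, with principal symbol $f(|\xi|_t^2)$. (This follows from the usual functional calculus for compactly supported $f$ by a dyadic decomposition.)
\item If $X\in h\B^{-1}$, then $(1-X)^{-1}\in\B^0$. On $H^0$ we can use the Neumann series, and on $H^s$ with $|s|\leq k$ we then use $(1-X)^{-1}=\sum_{j<2k}X^j+X^k(1-X)^{-1}X^k$.
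\item If $r>d$, then by Weyl's law for $\Delta$ the elements of $\B^{-r}$ have trace norm $O(h^{-d})$. If $r>d$ is an integer, the elements of $\V^{-r}\subset h^{r-d-\frac12}\B^{-d-\frac12}$ therefore have trace norm $O(h^{r-2d-\frac12})$.
\end{enumerate}

\subsection{Positive and negative frequencies}

Since $\til D_t$ anticommutes with $\mJ$, the principal symbol of $hA\in\Psi^1$ has the form $\omega\sigma$, where
\[
\omega:=N\big(|\xi|_t^2+\mu^2\big)^{\frac12}
\]
is scalar, and where $\sigma\in S^0$ satisfies $\sigma^2=1$.
Because $\mu^2\in S_\delta$, the function $\Re\omega$ is a positive elliptic symbol of order $1$, and
\begin{align}
\label{eq:Im_omega}
\Re(i\omega) = \frac{N^2\,|\Im\mu^2|}{2\Re\omega}
\end{align}
is a positive elliptic symbol of order $-1$.
We consider the derivation $\fd X:=w^{-1}\partial_tX+[A,X]$.
The following lemma is a version of the construction of adiabatic projections in \cite{Nen93,Sjo93} (see \cite{GSt22} for Dirac fields). What matters for us is the dependence on $w$.

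\begin{lem}
\label{lem:proj}
There is a polynomial collection of idempotents $\Pi^+=\Pi^+_w(t)\in\Psi^0$ with principal symbol $\frac12(1+\sigma)$, such that $\fd\Pi^+$ and its $t$-derivatives are negligible.
\end{lem}
\begin{proof}
We construct, by induction on $k\geq1$, a polynomial $Q$ in $w^{-1}$ with coefficients in $\Psi^0$ and with principal symbol $\frac12(1+\sigma)$, such that
\[
Q^2-Q\in h^k\Psi^{-k} , \qquad \fd Q\in h^{k-1}\Psi^{1-k} .
\]
For $k=1$ we take $Q=\Op(\frac12(1+\sigma))$.
Given $Q$, let $e$ and $f$ be the principal symbols of $h^{-k}(Q^2-Q)$ and $h^{1-k}\fd Q$. Both are polynomials in $w^{-1}$.
Since $Q$ commutes with $Q^2-Q$, we have $\sigma e=e\sigma$.
Taking principal symbols in $\fd(Q^2-Q)=(\fd Q)Q+Q\,\fd Q-\fd Q$ gives $\omega[\sigma,e]=\frac12(\sigma f+f\sigma)$, so $\sigma f=-f\sigma$.
Adding $h^k\Op(q)$ to $Q$, with $q\in S^{-k}$, replaces $e$ by $e+\frac12(\sigma q+q\sigma)$ and $f$ by $f+\omega[\sigma,q]$.
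Both vanish for $q:=-\sigma\big(e+(2\omega)^{-1}f\big)$, which completes the induction.

For each $w$, an asymptotic sum of these corrections gives $Q\in\Psi^0$ for which $Q^2-Q$ and $\fd Q$ are negligible, along with their $t$-derivatives. For small $h$, the operator
$\Pi^+:=\frac12+(Q-\frac12)\big(1+4(Q^2-Q)\big)^{-\frac12}$
is an idempotent which differs negligibly from $Q$.
\end{proof}

We set
\[
\Pi^-:=1-\Pi^+ , \qquad A^\flat:=A-[\fd\Pi^+,\Pi^+] , \qquad \fd^\flat X:=w^{-1}\partial_tX+[A^\flat,X] .
\]
Then $A-A^\flat$ is negligible.
From $\fd\Pi^+=(\fd\Pi^+)\Pi^++\Pi^+\fd\Pi^+$ we obtain $\fd^\flat\Pi^\pm=0$. In other words, $\partial_t+wA^\flat$ commutes exactly with $\Pi^\pm$.

\begin{lem}
\label{lem:prop}
There are operators $U_\pm(t,t')=\Pi^\pm(t)U_\pm(t,t')\Pi^\pm(t')$ in $\B^0$, defined and strongly continuous for $\pm(t-t')\geq0$, with the following properties.
\begin{enumerate}
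\item We have $U_\pm(t,t)=\Pi^\pm(t)$, $\partial_tU_\pm=-wA^\flat(t)U_\pm$ and $\partial_{t'}U_\pm=wU_\pm A^\flat(t')$.
\item For $f\in L^2(I,H^s)$, the solutions $\phi\in C(I,H^s)$ of $(\partial_t+wA^\flat)\phi=f$ are precisely
\begin{align}
\label{eq:Duhamel}
\phi(t) = U_+(t,0)v_+ + U_-(t,T)v_- + \int_0^tU_+(t,t')f(t')dt' - \int_t^TU_-(t,t')f(t')dt' ,
\end{align}
where $v_+=\Pi^+\phi(0)\in\Pi^+(0)H^s$ and $v_-=\Pi^-\phi(T)\in\Pi^-(T)H^s$ are arbitrary.
\item For $|t-t'|\geq T/2$, the operators $U_\pm(t,t')$ lie in $\V^0$ if $w=i$, and are negligible if $w>0$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider
\begin{align}
\label{eq:L}
L_\pm := \pm wA^\flat+2wh^{-1}\Pi^\mp\Op(\omega)\Pi^\mp \;\in\; h^{-1}\Op(w\omega)+\Psi^0 .
\end{align}
The operator $\pm\partial_t+L_\pm$ commutes with $\Pi^+$ and $\Pi^-$, and on the range of $\Pi^\pm$ it equals $\pm(\partial_t+wA^\flat)$.
Let $r:=-\frac12$ if $w=i$, and $r:=\frac12$ if $w>0$.
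By \eqref{eq:Im_omega}, $b:=(\Re w\omega)^{\frac12}$ is an elliptic symbol of order $r$.
Conjugation by $(1+h^2\Delta)^{s/2}$ changes $L_\pm$ by an element of $\Psi^0$, and the real part of $L_\pm$ equals $h^{-1}\Op(b)^*\Op(b)$ modulo $\Psi^0$.
Hence there are $c,C>0$, depending on $s$, such that
\[
\Re\la v|L_\pm v\ra_s \geq ch^{-1}\|v\|_{s+r}^2-C\|v\|_s^2 .
\]
It follows that the Cauchy problem for $\pm\partial_t+L_\pm$ is well-posed on every $H^s$ in the direction $\pm(t-t')\geq0$ (see \cite[\S23.1]{Hor85}), with solution operators $V_\pm(t,t')\in\B^0$.
The operators $U_\pm(t,t'):=V_\pm(t,t')\Pi^\pm(t')$ then satisfy the first two statements.

For $v(t)=V_\pm(t,t')v(t')$, the above inequality also shows that the integral of $\|v\|_{s+r}^2$ between $t'$ and $t$ is at most $Ch\|v(t')\|_s^2$.
Moreover, $\|v(t)\|_{s+r}\leq C\|v(t'')\|_{s+r}$ for all $t''$ between $t'$ and $t$.
Therefore $V_\pm(t,t')\in h^{\frac12}|t-t'|^{-\frac12}\B^{-r}$.
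For $|t-t'|\geq T/2$, we divide the time interval into $k$ equal parts and obtain $V_\pm(t,t')\in h^{k/2}\B^{-kr}$. This is the third statement.
\end{proof}

From here on we abbreviate $U_+:=U_+(T,0)$ and $U_-:=U_-(0,T)$.

\subsection{Reflection at the boundary}

\begin{lem}
\label{lem:refl}
There are operators $R_0=\Pi^+(0)R_0\Pi^-(0)$ and $R_T=\Pi^-(T)R_T\Pi^+(T)$ in $\Psi^{-1}+\B^{-\infty}$, forming polynomial collections in $\B^0$, such that \eqref{eq:APS} is equivalent to
\begin{align}
\label{eq:refl}
\Pi^+\phi(0)&=R_0\phi(0) , & \Pi^-\phi(T)&=R_T\phi(T) .
\end{align}
\end{lem}
\begin{proof}
We fix $t\in\{0,T\}$ and drop it from the notation. Let $\Sigma:=\Pi^+-\Pi^-$ and
\[
\Xi := P^+\Pi^++P^-\Pi^- = \tfrac12(1+\epsilon\Sigma) .
\]
We first invert $\Xi$. By (a), the involution $\Sigma_0:=(\til D+m\mJ)(\til D^2+m^2)^{-\frac12}$ lies in $\Psi^0$ and has principal symbol $\sigma$, so $\Sigma-\Sigma_0\in h\Psi^{-1}$.
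Since $\epsilon$ anticommutes with $\mJ$, the product of $\Xi_0:=\frac12(1+\epsilon\Sigma_0)$ with $\frac12(1+\Sigma_0\epsilon)$, in either order, equals
\[
\tfrac12\big(1+|\til D|(\til D^2+m^2)^{-\frac12}\big) .
\]
This is a normal operator with real part at least $\frac12$. As $\epsilon$ and $\Sigma_0$ commute with $\til D^2$, we find $\Xi_0^{-1}\in\B^0$.
Now $\Xi=\Xi_0(1-X)$, where $X\in h\B^{-1}$ is polynomial, and $\Xi_0$ is independent of $w$.
By (b) we have $\Xi^{-1}\in\B^0$. Since $\Xi^{-1}-\sum_{j<k}X^j\Xi_0^{-1}\in h^k\B^{-k}$, the inverse is again polynomial.

Next, let $f$ be a smooth function with $f(x)=x^{-\frac12}$ for $x\geq1$.
Then $\epsilon-h\til Df(h^2\til D^2)\in\B^{-\infty}$, and $f(x)-(x+\mu^2)^{-\frac12}$ is a symbol of order $-\frac32$. Hence (a) gives
\begin{align}
\label{eq:eps_Sigma}
2(P^+-\Pi^+) = \epsilon-\Sigma\in\Psi^{-1}+\B^{-\infty} .
\end{align}
Thus $\Xi=1-\frac12\epsilon(\epsilon-\Sigma)$ has an inverse modulo $\B^{-\infty}$ in $\Psi^0$, given by an asymptotic Neumann series. Consequently $\Xi^{-1}\in\Psi^0+\B^{-\infty}$.

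We define $R_0:=-\Xi^{-1}P^+\Pi^-$ at $t=0$, and $R_T:=-\Xi^{-1}P^-\Pi^+$ at $t=T$.
These operators lie in $\Psi^{-1}+\B^{-\infty}$ by \eqref{eq:eps_Sigma}, and they have the stated ranges because $\Xi\Pi^\pm=P^\pm\Xi$.
Finally, $P^+=\Xi(\Pi^+-R_0)$ at $t=0$, and $P^-=\Xi(\Pi^--R_T)$ at $t=T$.
\end{proof}

A round trip between the two hypersurfaces is described by the operators
\[
K_0:=R_0U_-R_TU_+ , \qquad K_T:=R_TU_+R_0U_- .
\]
They lie in $\V^{-2}\subset h\B^{-1}$, so by (b) we have $(1-K_0)^{-1},(1-K_T)^{-1}\in\B^0$.

\begin{prop}
\label{prop:Green}
For large $|m|$, the operator $\partial_t+wA$ on $\Dom\D_w'$ has a bounded inverse $G$.
It is given by an operator-valued kernel $G(t,t')$, which is strongly continuous up to the diagonal from either side, with $G(t+0,t)-G(t-0,t)=1$.
Modulo a kernel of trace norm $O(h^\infty)$, it equals
\begin{align}
\label{eq:Green}
G^\flat(t,t') := \pm U_\pm(t,t') + U_+(t,0)G_0(t') + U_-(t,T)G_T(t') \qquad \text{for } \pm(t-t')>0 ,
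\end{align}
where
\begin{align*}
G_0(t') &:= (1-K_0)^{-1}R_0\big(U_-R_TU_+(T,t')-U_-(0,t')\big) , \\
G_T(t') &:= (1-K_T)^{-1}R_T\big(U_+(T,t')-U_+R_0U_-(0,t')\big) .
\end{align*}
\end{prop}
\begin{proof}
Let $f\in L^2(I,H^0)$. Any solution in $\Dom\D_w'$ of $(\partial_t+wA^\flat)\phi=f$ lies in $C(I,H^{-1})$, and therefore has the form \eqref{eq:Duhamel}. The conditions \eqref{eq:refl} become
\begin{align*}
v_+ &= R_0U_-v_- - R_0\int_IU_-(0,t')f(t')dt' , &
v_- &= R_TU_+v_+ + R_T\int_IU_+(T,t')f(t')dt' .
\end{align*}
The unique solution of this system in $H^{-1}$ is $v_+=\int_IG_0f$ and $v_-=\int_IG_Tf$, and it lies in $H^0$.
Thus $G^\flat$ is the inverse of $\partial_t+wA^\flat$. Its kernel is uniformly bounded, with jump $\Pi^++\Pi^-=1$.
Since $A-A^\flat$ has trace norm $O(h^\infty)$ for each $t$, the series $G=\sum_{j\geq0}\big(wG^\flat(A^\flat-A)\big)^jG^\flat$ converges, and the terms with $j\geq1$ sum to a strongly continuous kernel of trace norm $O(h^\infty)$.
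\end{proof}

By \eqref{eq:A}, we obtain the resolvents $\mR:=(\D_w'-im)^{-1}=iwGB$ and $(\D_w'+im)^{-1}=-\gamma\mR\gamma$. Hence
\begin{align}
\label{eq:square}
(\D_w'^2+z)^{-1} = \frac w{2m}\big(GB+\gamma GB\gamma\big) .
\end{align}
In particular $\D_w$ is closed. For $w>0$ it coincides with the self-adjoint operator of Theorem \ref{thm:GS}, because it extends that operator and $im$ lies in both resolvent sets.

\subsection{Discreteness of the spectrum}

\begin{thm}
\label{thm:discrete}
For every $\delta$, and for all sufficiently large $z\in S_\delta$, the operator $\D^2+z$ is invertible, and its inverse lies in the Schatten class $\mL^p$ for every $p>d$.
The spectrum of $\D$ consists of isolated eigenvalues $\lambda$ of finite algebraic multiplicity, and $\sum_\lambda(1+|\lambda|^2)^{-p}<\infty$ for $p>d$.
Only finitely many $\lambda^2$ lie in the sector $-S_\delta$.
\end{thm}
Here and below, eigenvalues are repeated according to their algebraic multiplicity.
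\begin{proof}
We take $w=i$ and fix a large $m$. It suffices to show that $\mR^2\in\mL^p$.
Indeed, $(\D'^2+z)^{-1}$ is the product of $\mR^2$ with a bounded operator, and the other statements follow from Proposition \ref{prop:Green}, the Riesz theory of operators with a compact power, and Weyl's inequality \cite{Sim05}.

Since $A-A^*$ has order zero, the Cauchy problem for $\partial_t+iA$ is well-posed in both directions on every $H^s$. Let $U(t)$ be its solution operator from $0$ to $t$, and consider
\[
\mW^s := \{\phi\in L^2(I,H^s) : (\partial_t+iA)\phi\in L^2(I,H^s)\} = \{ U(\cdot)v(\cdot) : v\in H^1(I,H^s) \} .
\]
Then $\mR$ maps $L^2(I,H^0)$ boundedly into $\mW^0\subset C(I,H^0)$.
Let $A_0^\sharp$ be a smooth family of parametrices for $A_0$, and let $Q:=\frac i2A_0^\sharp B$, which has order $-1$.
Since $A_0B+BA_0$ has order zero, the operator $i[A,Q]+B$ has order $-1$.

Let $\phi_1:=\mR f$ and $\phi_2:=\mR\phi_1$, so that $(\partial_t+iA)\phi_2=-B\phi_1$.
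Then $u:=\phi_2-Q\phi_1\in\mW^0$ satisfies
\[
(\partial_t+iA)u\in L^2(I,H^1) , \qquad P_0^+u(0)\in H^1 , \qquad P_T^-u(T)\in H^1 .
\]
By Lemma \ref{lem:proj} we have $(\partial_t+iA)\Pi^\pm u\in L^2(I,H^1)$, and by \eqref{eq:eps_Sigma} we have $\Pi^+u(0),\Pi^-u(T)\in H^1$.
Solving the Cauchy problem forwards for $\Pi^+u$ and backwards for $\Pi^-u$, we find $u\in\mW^1$, with norm bounded in terms of $f$.

We have thus written $\mR^2f=u+Q\phi_1$ with $u\in\mW^1$ and $\phi_1\in\mW^0$.
Both the inclusion $\mW^1\to L^2(I,H^0)$ and the map $Q\colon\mW^0\to L^2(I,H^0)$ factor through the inclusion $H^1(I)\otimes H^1\to L^2(I)\otimes H^0$.
For the second map, this follows by writing
\[
QUv=\big(QU(1+\Delta)^{\frac12}\big)(1+\Delta)^{-\frac12}v .
\]
The latter inclusion has singular values of size $j^{-1}k^{-1/d}$, for $j,k\geq1$, so it lies in $\mL^p$ for $p>d$.
\end{proof}

\begin{remark}
The resolvent of $\D$ itself need not be compact.
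If $N=1$ and $D_t$ is constant and invertible, then $\D^{-1}$ is an infinite direct sum of Volterra-type operators of equal norm.
The square gains a derivative because $B$ interchanges positive and negative frequencies.
\end{remark}

\section{Wick rotation of resolvent traces}
\label{sec:Wick}

\subsection{Propagation along zigzags}

For $\beta>1$, let $\X$ be the compact manifold obtained from $T^*M\setminus0$ by identifying $\xi$ with $\beta\xi$. The flows $\Phi^\pm_{t,t'}$ descend to $\X$.
We use $\X$ instead of the cosphere bundle because it detects redshift:
if $\kappa^j$ has no fixed point in $T^*M\setminus0$, and if $\kappa^{j}$ and $\kappa^{-j}$ stretch covectors by factors less than $\beta$, then $\kappa^j$ has no fixed point in $\X$.

A function $q\in C^\infty(\X)$ defines a symbol in $S^0$, after multiplication by a fixed cut-off function which vanishes near the zero section and equals $1$ outside a compact set. We write $\hat q\in\Psi^0$ for its quantisation.

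\begin{defn}
A family $X\in\B^0$ is \emph{carried by} a diffeomorphism $\chi$ of $\X$ if $\hat qX\hat q'\in\B^{-\infty}$ for all $q,q'\in C^\infty(\X)$ with $\supp q\cap\chi(\supp q')=\emptyset$.
\end{defn}

The elements of $\Psi^0+\B^{-\infty}$ are carried by the identity.
If $X_1$ and $X_2$ are carried by $\chi_1$ and $\chi_2$, then $X_1X_2$ is carried by $\chi_1\circ\chi_2$. To see this, we insert between the two factors the identity $1=\hat q+\widehat{1-q}$, which holds modulo $\B^{-\infty}$, for a suitable $q$.

Given $C=C(t)\in\Psi^0$, we define
\begin{align}
\label{eq:C_pm}
C_+ &:= w\int_IU_+(T,t)C(t)U_+(t,0)dt , & C_- &:= w\int_IU_-(0,t)C(t)U_-(t,T)dt .
\end{align}

\begin{lem}
\label{lem:carried}
Let $w=i$. Then $U_\pm(t,t')$ is carried by $\Phi^\pm_{t,t'}$. The operators $C_\pm$ lie in $\V^0$ and are carried by $\kappa_\pm$.
\end{lem}
\begin{proof}
We treat the upper sign; the other case follows by reversing time.
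For the first statement it suffices to consider $V_+(t,t')$.
Suppose that $\supp q\cap\Phi^+_{t,t'}(\supp q')=\emptyset$.
We choose $q_0,q_1,\ldots\in C^\infty(\X)$, with supports disjoint from $\supp q'$, such that $q_0=1$ near $\Phi^+_{t',t}(\supp q)$ and $q_{j+1}=1$ near $\supp q_j$.
Let $Q_j(\tau)$ be the quantisation of $q_j\circ\Phi^+_{t',\tau}$.
For $|\xi|\geq1$, the function $\omega-N|\xi|_\tau$ is a symbol of order $-1$. By \eqref{eq:L} and the transport equation for $q_j\circ\Phi^+_{t',\tau}$, we therefore have
\[
E_j := \partial_\tau Q_j+[L_+,Q_j]\in\Psi^{-1} , \qquad E_j(1-Q_{j+1})\in\B^{-\infty} .
\]
Duhamel's formula gives
\[
Q_j(\tau)V_+(\tau,t')\hat q' = V_+(\tau,t')\hat q_j\hat q' + \int_{t'}^\tau V_+(\tau,\tau')E_j(\tau')V_+(\tau',t')\hat q'd\tau' ,
\]
where the first term lies in $\B^{-\infty}$.
So if $Q_{j+1}V_+\hat q'\in\B^{-k}$, then $Q_jV_+\hat q'\in\B^{-k-1}$.
By induction on $k$, all these operators lie in $\B^{-\infty}$. Since $\hat q(1-Q_0(t))\in\B^{-\infty}$, this proves the first statement.

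The same functions $q_j$ serve for all nearby values of $t$ and $t'$, so the bounds are locally uniform in these variables.
Thus the integrand of $C_+$ is carried by $\kappa_+$ uniformly in $t\in I$.
It lies in $\V^0$ by Lemma \ref{lem:prop}, because either $t\geq T/2$ or $T-t\geq T/2$.
\end{proof}

\begin{lem}
\label{lem:no_echo}
Let $X_1,X_2\in\V^0$ be carried by $\chi_1$ and $\chi_2$, and suppose that each member of the family $X_2$ is trace class.
If $\chi_1\circ\chi_2$ has no fixed point in $\X$, then $\Tr(X_1X_2)=O(h^\infty)$.
\end{lem}
\begin{proof}
Let $\{q_a\}$ be a finite partition of unity on $\X$, and let $p_a=1$ near $\supp q_a$.
If the supports of the $p_a$ are small enough, then for each pair $(a,b)$ we have $\supp p_a\cap\chi_1(\supp p_b)=\emptyset$ or $\supp p_b\cap\chi_2(\supp p_a)=\emptyset$.
We have $1-\sum_a\hat q_a\hat p_a\in\B^{-\infty}$, and the product of this operator with a damped family is negligible. Hence
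\[
\Tr(X_1X_2) = \sum_{a,b}\Tr\big((\hat p_aX_1\hat q_b)(\hat p_bX_2\hat q_a)\big) + O(h^\infty) .
\]
In each term one factor lies in $\B^{-\infty}$ and the other is damped, so the product is negligible.
\end{proof}

\subsection{Comparison of the two signatures}

For $\ell\geq0$, let $c_1,\ldots,c_{2\ell+1}\in\C$ be the unique solution of the Vandermonde system
\begin{align}
\label{eq:weights}
\sum_{w=1}^{2\ell+1}c_w\,w^j = i^j , \qquad -\ell\leq j\leq\ell .
\end{align}

\begin{thm}
\label{thm:Wick}
Let $J$ be an integer with $2J+2\geq n$, and suppose that there is no closed zigzag of length at most $J$. Write $s_*:=d-J-\frac14$.
Let $k>d$ be an integer, and let $a$ be a smooth endomorphism of $E\oplus E$ over $Z$ which commutes with $\gamma$.
Then, for all sufficiently large $\ell$, we have
\[
\Tr\big(a(\D^2+z)^{-k}\big) = \sum_{w=1}^{2\ell+1}c_w\Tr\big(a(\D_w^2+z)^{-k}\big) + O\big(|z|^{s_*-k}\big)
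\]
as $z\to\infty$ in $S_\delta$.
\end{thm}
\begin{proof}
Since $a$ commutes with $N$, we may replace $\D_w$ by $\D_w'$.
We put $r:=2J+2>d$, and we write $\equiv$ for equality modulo $O(h^{r-2d-\frac12})$. By (c), the trace of an element of $\V^{-r}$ or of $h^r\B^{-r}$ is $\equiv0$.
We choose $\beta$ so large that $\kappa,\ldots,\kappa^J$ have no fixed points in $\X$.
There are five steps.
\begin{enumerate}
\item \emph{Regularisation.}
Let $\Theta:=\chi(\rho^{-2}\Delta)$, where $\chi\in C_c^\infty(\R)$ satisfies $\chi(0)=1$, and where $\rho\geq|m|$ is an auxiliary parameter.
This operator has finite rank and commutes with $\gamma$.
By (a), the operator $C:=B\Theta a$ lies in $\Psi^0$ \emph{uniformly in $\rho$}, and all estimates below are uniform in $\rho$ as well.

If $\phi\in\Dom\D_w'^2$, then $\phi$ and $\D_w'\phi$ lie in $H^1(I,H^{-1})$, so that $\phi\in H^2(I,H^{-2})$.
Hence $\Theta a(\D_w'^2+z)^{-1}$ maps into $H^2(I,\Ran\Theta)$. It is therefore trace class, and its trace $\mT_w(z)$ is holomorphic in $z$ for fixed $\rho$.
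The kernel of \eqref{eq:square} has no jump on the diagonal, since $B+\gamma B\gamma=0$.
So the trace is the integral of the kernel over the diagonal, and Proposition \ref{prop:Green} gives
\begin{align}
\label{eq:T}
m\mT_w(z) = w\int_I\Tr\big(G(t+0,t)C(t)\big)dt \equiv w\int_I\Tr\big(G^\flat(t+0,t)C(t)\big)dt .
\end{align}

\item \emph{Integration by parts.}
We write $X_\off:=\Pi^+X\Pi^-+\Pi^-X\Pi^+$, and we note that $\fd^\flat$ commutes with $X\mapsto X_\off$.
Let $\iota X:=h\big(\Op(\frac{\sigma}{2\omega})X\big)_\off$.
If $X=X_\off\in h^j\Psi^{-j}$, then the principal symbol $x$ of $h^{-j}X$ anticommutes with $\sigma$, so $[\omega\sigma,\frac\sigma{2\omega}x]=x$.
This means that $X-\fd^\flat\iota X\in h^{j+1}\Psi^{-j-1}$. Consequently, the operator
\[
Y := \sum_{j=0}^{r-1}\iota(1-\fd^\flat\iota)^jC_\off \in h\Psi^{-1}
\]
satisfies $Y=Y_\off$ and $\fd^\flat Y-C_\off\in h^r\Psi^{-r}$.
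Each $Y(t)$ has finite rank. Since $\iota$ and $\fd^\flat\iota$ preserve polynomial collections in $\Psi^0$, the collection $Y=Y_w$ is polynomial.
By Lemma \ref{lem:prop}, the derivative of $U_-(0,t)Y(t)U_+(t,0)$ is $wU_-(0,t)(\fd^\flat Y)U_+(t,0)$, and similarly for $U_+(T,t)Y(t)U_-(t,T)$. Thus, modulo $h^r\B^{-r}$, we have
\begin{align}
\label{eq:parts}
\begin{split}
w\int_IU_-(0,t)C(t)U_+(t,0)dt &= U_-Y(T)U_+ - \Pi^-Y(0)\Pi^+ , \\
w\int_IU_+(T,t)C(t)U_-(t,T)dt &= \Pi^+Y(T)\Pi^- - U_+Y(0)U_- .
\end{split}
\end{align}

\item \emph{Decomposition of the trace.}
We insert \eqref{eq:Green} into \eqref{eq:T}, and move the factors $U_+(t,0)$ and $U_-(t,T)$ cyclically to the right of $C(t)$.
Using \eqref{eq:C_pm}, \eqref{eq:parts} and $(1-K)^{-1}=1+(1-K)^{-1}K$, we obtain
\begin{align}
\label{eq:decomp}
\begin{split}
m\mT_w(z) &\equiv \int_I\Tr\big(w\Pi^+(t)C(t)\big)dt + \Tr\big(R_0Y(0)\big) + \Tr\big(R_TY(T)\big) \\
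&\qquad + \Tr\big((1-K_0)^{-1}R_0U_-X_+\big) + \Tr\big((1-K_T)^{-1}R_TU_+X_-\big) ,
\end{split}
\end{align}
with the trace class operators
\begin{align*}
X_+ &:= R_TC_+ - Y(T)U_+ + R_TU_+R_0Y(0) , \\
X_- &:= -R_0C_- - Y(0)U_- + R_0U_-R_TY(T) .
\end{align*}

\item \emph{The second line of \eqref{eq:decomp} is $\equiv0$.}
For $w>0$ this is clear, because $U_\pm$ is negligible and $X_\pm\in\B^0$.
Let $w=i$. By Lemmas \ref{lem:prop}, \ref{lem:refl} and \ref{lem:carried}, the operator $X_\pm$ lies in $\V^{-1}$ and is carried by $\kappa_\pm$. We expand
\[
(1-K_0)^{-1}R_0U_-X_+ = \sum_{j=1}^J\big(K_0^{j-1}R_0U_-\big)X_+ + (1-K_0)^{-1}K_0^JR_0U_-X_+ .
\]
The last term lies in $\V^{-r}$.
In the $j$-th term of the sum, the first factor is damped and is carried by $\kappa^{j-1}\circ\kappa_-$.
Since $\kappa^{j-1}\circ\kappa_-\circ\kappa_+=\kappa^j$ has no fixed point, the trace of this term is $O(h^\infty)$ by Lemma \ref{lem:no_echo}.
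The same argument applies to the term with $X_-$, because $(\kappa_+\circ\kappa_-)^j$ is conjugate to $\kappa^j$.

\item \emph{Interpolation.}
The three operators in the first line of \eqref{eq:decomp} form polynomial collections.
For any polynomial collection $X_w$, it follows from \eqref{eq:weights} that $X_i-\sum_wc_wX_w\in h^r\B^{-r}$ once $\ell$ is large enough. We conclude that
\[
\mT_i(z)-\sum_{w=1}^{2\ell+1}c_w\mT_w(z) = O\big(h^{r-2d+\frac12}\big) = O\big(|z|^{s_*-1}\big) ,
\]
uniformly for $\rho\geq|z|^{\frac12}$.
We use this estimate in the larger sector $S_{\delta/2}$, and apply Cauchy's inequality on discs of radius proportional to $|z|$.
The $(k-1)$-th derivative of the left-hand side is then $O(|z|^{s_*-k})$ in $S_\delta$, uniformly for $\rho\geq2|z|^{\frac12}$. Now
\[
\partial_z^{k-1}\mT_w(z) = (-1)^{k-1}(k-1)!\,\Tr\big(\Theta a(\D_w'^2+z)^{-k}\big) ,
\]
and $(\D_w'^2+z)^{-k}$ is trace class by Theorems \ref{thm:GS} and \ref{thm:discrete}.
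Since $\Theta\to1$ strongly as $\rho\to\infty$, the statement follows.
\qedhere
\end{enumerate}
\end{proof}

\begin{remark}
For $a=\gamma$ the non-zero eigenvalues cancel, and each trace equals $z^{-k}$ times the graded index.
Since $\sum_wc_w=1$, for $J\geq d$ we recover the equality of the Lorentzian and Riemannian APS indices, which is known without any assumption on zigzags \cite{BS19,DR21}.
\end{remark}

\section{The spectral action}
\label{sec:action}

\subsection{Asymptotic expansions}

Let $\nu$ be the algebraic multiplicity of $0$ as an eigenvalue of $\D$. By Theorem \ref{thm:discrete}, the \emph{spectral zeta function}
\[
\zeta(s) := \sum_{\lambda\neq0}(\lambda^2)^{-s} , \qquad -\tfrac{3\pi}2<\arg\lambda^2\leq\tfrac\pi2 ,
\]
converges absolutely for $\Re s>d$.
Since the eigenvalues are complex, we use holomorphic cut-off functions in the spectral action.

\begin{defn}
Let $\Omega_\delta:=\C\setminus\{x\in-S_\delta : |x|\geq\delta\}$.
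A function $f$ is called \emph{admissible} if, for some $\delta$, it is holomorphic on $\Omega_\delta$ and decays there faster than any power of $|x|^{-1}$.
Its \emph{moments} are $f_s:=\Gamma(s)^{-1}\int_0^\infty f(x)x^{s-1}dx$, continued to an entire function of $s$. In particular, $f_0=f(0)$.
\end{defn}

An example is $f(x)=\exp\big(-(1+ix)^{\frac12}\big)$. We can now state our main result.

\begin{thm}
\label{thm:main}
Let $J$ be an integer with $2J+2\geq n$, and suppose that there is no closed zigzag of length at most $J$.
Write $s_*:=d-J-\frac14$ and $j_*:=2J+2-n$.
Then there are complex numbers
\begin{align}
\label{eq:Lor_coeff}
a_j = i\,(4\pi)^{-\frac n2}\int_Zu_j(\D^2)\,\dvol_g + b_j \qquad\text{and}\qquad a_j' \qquad (0\leq j\leq j_*) ,
\end{align}
where $b_0=0$, where $a_j'=0$ for $j\leq n$, and where $b_j$ and $a_j'$ depend only on the data in an arbitrarily small neighbourhood of $\partial Z$, such that the following statements hold.
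\begin{enumerate}
\item For each integer $k>d$ and each $\delta$, we have as $z\to\infty$ in $S_\delta$ that
\[
\sum_\lambda(\lambda^2+z)^{-k} = \sum_{j=0}^{j_*}\big(a_j-a_j'\partial_s\big)\Big(\frac{\Gamma(k-s)}{\Gamma(k)}z^{s-k}\Big)\Big|_{s=s_j} + O\big(|z|^{s_*-k}\big) .
\]
\item The following function extends holomorphically to $\Re s>s_*$:
\[
\Gamma(s)\zeta(s) + \frac\nu s - \sum_{j=0}^{j_*}\Big(\frac{a_j}{s-s_j}-\frac{a_j'}{(s-s_j)^2}\Big) .
\]
\item For each admissible $f$, we have as $\Lambda\to\infty$ that
\[
\sum_\lambda f\Big(\frac{\lambda^2}{\Lambda^2}\Big) = \sum_{j=0}^{j_*}\big(a_j-a_j'\partial_s\big)\big(f_s\Lambda^{2s}\big)\Big|_{s=s_j} + O\big(\Lambda^{2s_*}\big) ,
\]
where the left-hand side converges absolutely.
\end{enumerate}
If there are no closed zigzags at all, these expansions hold to all orders, and $\zeta$ is meromorphic on $\C$ and regular at $s=0$.
\end{thm}
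\begin{proof}
\begin{enumerate}
\item By Lidskii's theorem \cite{Sim05}, the left-hand side equals $\Tr(\D^2+z)^{-k}$.
The inequality $s_j>s_*$ is equivalent to $j\leq j_*$, and no $s_j$ equals $s_*$.
Hence Theorems \ref{thm:Wick} and \ref{thm:GS} give the expansion, with $a_j:=\sum_wc_wa_j(w)$ and $a_j':=\sum_wc_wa_j'(w)$ for any sufficiently large $\ell$.
By the uniqueness of asymptotic expansions, these numbers are independent of $\ell$, and then also of $k$ and $\delta$.
The first term of \eqref{eq:Riem_coeff} is a Laurent polynomial in $w$. So for large $\ell$, \eqref{eq:weights} yields \eqref{eq:Lor_coeff} with $b_j:=\sum_wc_wb_j(w)$.

\item By Theorem \ref{thm:discrete}, we can choose a small $\eta>0$ such that no $\lambda^2$ has its argument in $(\frac\pi2,\frac\pi2+2\eta]$.
On the ray $\arg z=\eta-\frac\pi2$ we then have $|\lambda^2+z|\geq c(|\lambda|^2+|z|)$ with $c>0$.
For $d<\Re s<k$, we may integrate term by term along this ray, and find
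\[
\frac{\Gamma(s)\Gamma(k-s)}{\Gamma(k)}\zeta(s) = \int z^{k-1-s}\Big(\sum_\lambda(\lambda^2+z)^{-k}-\nu z^{-k}\Big)dz .
\]
The integral over $|z|\leq1$ is holomorphic for $\Re s<k$.
In the integral over $|z|\geq1$ we insert the first statement. The remainder contributes a function which is holomorphic for $\Re s>s_*$, and the other terms give the stated poles.

\item Let $\til f$ be the rapidly decaying holomorphic function on $\Omega_\delta$ with $\til f^{(k-1)}=f$.
By Theorem \ref{thm:discrete}, all $\lambda^2/\Lambda^2$ lie in $\Omega_{\delta/4}$ for large $\Lambda$.
For $x\in\Omega_{\delta/4}$ and $y\in\partial\Omega_{\delta/2}$ we have $|y-x|\geq c(|x|+|y|)$. We may therefore sum Cauchy's formula for $\til f^{(k-1)}$ over the eigenvalues:
\[
\sum_\lambda f\Big(\frac{\lambda^2}{\Lambda^2}\Big) = \frac{(-1)^k(k-1)!}{2\pi i}\Lambda^{2k}\int_{\partial\Omega_{\delta/2}}\til f(y)\sum_\lambda(\lambda^2-\Lambda^2y)^{-k}dy .
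\]
On the contour, $z=-\Lambda^2y$ lies in $S_{\delta/2}$ and satisfies $|z|\geq\delta\Lambda^2/2$, so we can insert the first statement. The remainder contributes $O(\Lambda^{2s_*})$.
For $0<\Re s<k$ we have
\[
\frac{\Gamma(k-s)}{\Gamma(k)}z^{s-k} = \frac1{\Gamma(s)}\int_0^\infty x^{s-1}(x+z)^{-k}dx ,
\]
so the contour integral turns this function of $z$ into $\Gamma(s)^{-1}\int_0^\infty x^{s-1}f(x/\Lambda^2)dx=f_s\Lambda^{2s}$.
By analytic continuation the same holds for all $\Re s<k$, and we may differentiate in $s$.
\qedhere
\end{enumerate}
\end{proof}

Every globally hyperbolic spacetime is isometric to one of the form $(M\times\R,g_t-N^2dt^2)$, where the level sets of $t$ are Cauchy hypersurfaces \cite{BS05}.
Combining Theorem \ref{thm:main} with Remark \ref{rem:Dirac} and Proposition \ref{prop:generic}, we therefore obtain:

\begin{coro}
Consider any even-dimensional globally hyperbolic spin spacetime with compact Cauchy hypersurfaces, and any splitting as above.
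Then, for all $T>0$ outside a meagre set of measure zero, the expansions of Theorem \ref{thm:main} hold to all orders for every twisted Dirac operator on $M\times[0,T]$.
\end{coro}

\subsection{Four-dimensional spacetimes}

For the spin Dirac operator with $n=4$, the Lichnerowicz formula gives $u_0=4$ and $u_2=-\frac13\Scal_g$.
The numbers \eqref{eq:DGK} are independent of $w$, so they are equal to $b_1$ and $b_2$.
Taking $J=2$ in Theorem \ref{thm:main}, we find:

\begin{coro}
Let $\D$ be the spin Dirac operator of a four-dimensional spacetime $Z=M\times[0,T]$ without closed zigzags of length one or two.
Then $\zeta$ extends meromorphically to $\Re s>\frac34$, with at most simple poles at $s=2$, $\frac32$ and $1$.
The residues are given by \eqref{eq:intro} and by
\[
\Res_{s=3/2}\zeta(s) = \frac1{4\pi^2}\Big(\frac4{3\pi}-1\Big)\Vol(\partial Z) .
\]
In particular, the eigenvalues of $\D$ determine the volume of $Z$, the volume of $\partial Z$, and the Einstein--Hilbert action of $g$.
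\end{coro}

By Proposition \ref{prop:generic}, the hypothesis holds for an open set of values of $T$ which has full measure and contains all small $T$.

Next we consider almost-commutative spacetimes.
Let $V\to Z$ be a Hermitian bundle of rank $r$ with a grading $\gamma_V$, an even unitary connection with curvature $-iF$, and an odd self-adjoint endomorphism $\varphi$ (the Higgs field).
Let $D_t^V$ and $\D_w^V$ be the Dirac operators twisted by $V$, and consider the family $D_t:=\gamma_VD_t^V-i\gamma_V\varphi$.
Conjugation by the unitary involution $\frac12(1+\gamma_V)+\frac12\mJ(1-\gamma_V)$ maps $\gamma$ to $\gamma\gamma_V$ and $\varphi$ to $\mJ\varphi$.
It therefore maps $\D_w$ to $\D_w^V+\gamma\varphi$, which is the usual Dirac operator of an almost-commutative geometry.
Its Seeley--DeWitt coefficients are well known \cite{CC97,Sui15}:
\begin{align*}
u_0 &= 4r , \qquad\qquad u_2 = -\tfrac r3\Scal_g-4\tr\varphi^2 , \\
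u_4 &= \tr\big(\tfrac23F_{\alpha\beta}F^{\alpha\beta}+2\nabla_\alpha\varphi\nabla^\alpha\varphi+2\varphi^4+\tfrac13\Scal_g\varphi^2\big) - \tfrac r{20}W_{\alpha\beta\gamma\delta}W^{\alpha\beta\gamma\delta} + \cdots ,
\end{align*}
where $W$ is the Weyl tensor, and where the dots stand for a multiple of the Gauss--Bonnet density and a divergence. All indices are now raised with the Lorentzian metric. Taking $J=3$, we find:

\begin{coro}
If there is no closed zigzag of length at most three, then the eigenvalues of the almost-commutative Lorentzian Dirac operator satisfy, for each admissible $f$,
\[
\sum_\lambda f\Big(\frac{\lambda^2}{\Lambda^2}\Big) = \frac i{16\pi^2}\int_Z\big(f_2\Lambda^4u_0+f_1\Lambda^2u_2+f(0)u_4\big)\dvol_g + \sum_{j=1}^4f_{s_j}b_j\Lambda^{4-j} + O\big(\Lambda^{-\frac12}\big) .
\]
\end{coro}

The numbers $b_j$ do not change under variations of the fields which are supported in the interior of $Z$, so they do not affect the field equations.

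\subsection{The Einstein static universe}

We finish by showing that closed zigzags have to be excluded.
Let $M$ be the unit sphere $S^3$, let $N=1$, and let $D_t=D$ be the spin Dirac operator of $S^3$.
Then $\kappa$ is the geodesic flow at time $2T$, so that $\kappa$ is the identity for $T=\pi$.
In this case $\Vol(Z)=2\pi^3$, and for $k=4$ the leading term in the first statement of Theorem \ref{thm:main} would be $\frac{i\pi}{12}z^{-2}$.

\begin{prop}
For $Z=S^3\times[0,\pi]$ and $z=-ix$, we have $\Tr(\D^2+z)^{-4}\sim-\frac{i\pi}4z^{-2}$ as $x\to+\infty$.
\end{prop}
\begin{proof}
The eigenvalues of $|D|$ are $\xi=\frac32,\frac52,\ldots$, with multiplicities $2(\xi^2-\frac14)$.
On each eigenvector of $D$, the operator $\D^2+z$ is the direct sum of two Sturm--Liouville operators $\partial_t^2+\xi^2+z$, with a Dirichlet condition at one end and a Robin condition at the other.
Writing $\omega=(\xi^2+z)^{\frac12}$, both have the characteristic function
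\[
Q_\xi(z) = \cos\pi\omega+\frac{i\xi}\omega\sin\pi\omega = e^{i\pi\omega}\cdot\frac{\omega+\xi}{2\omega}\cdot\Big(1+\frac{z\,e^{-2\pi i\omega}}{(\omega+\xi)^2}\Big) ,
\]
so the inverse of each has trace $\partial_z\log Q_\xi$. Therefore
\[
\Tr(\D^2+z)^{-4} = -\tfrac23\sum_\xi\big(\xi^2-\tfrac14\big)\partial_z^4\log Q_\xi(z) .
\]
Comparing sums with integrals, we see that the first factor of $Q_\xi$ contributes
\[
\frac{5i\pi}8\int_0^\infty\xi^2(\xi^2+z)^{-\frac72}d\xi + o(x^{-2}) = \frac{i\pi}{12}z^{-2}+o(x^{-2}) ,
\]
while the second factor contributes $O(x^{-\frac52})$.

Let $e_\xi(z)$ be the logarithm of the third factor. We substitute $z=xv$ and $\xi=xy$, where $|v+i|\leq\frac12$.
Since $e^{-2\pi i\xi}=-1$ and $\omega-\xi=z(\omega+\xi)^{-1}$, we have
\[
x^{-1}\xi^2e_\xi(xv) \to -\tfrac14v\,e^{-i\pi v/y} \qquad (x\to\infty) ,
\]
locally uniformly in $y>0$. For large $x$, the left-hand side is bounded uniformly in $\xi$ and $v$.
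Moreover, for large $\xi$ the function $e_\xi$ is holomorphic and $O(\xi^{-1})$ on the disc $|z|\leq\xi$.
By Cauchy's inequality, the fourth derivative of the left-hand side at $v=-i$ is therefore $O((1+y)^{-3})$.
By dominated convergence of the Riemann sums, the third factor contributes
\[
\frac16\int_0^\infty\partial_z^4\big(z\,e^{-i\pi z/\xi}\big)d\xi + o(x^{-2}) = -\frac{i\pi}3z^{-2}+o(x^{-2}) .
\]
Adding the three contributions proves the statement.
\end{proof}

\end{document}
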